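\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\wt}{\mathrm{wt}}

\title{Sidorenko's inequality and the constant in the random Ramsey theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a strictly $2$-balanced graph with $k\ge4$ edges. The theorem of R\"odl and Ruci\'nski locates, up to a constant factor, the point from which every $r$-colouring of the edges of $G(n,p)$ contains a monochromatic copy of $H$. We prove that this cannot happen until the number of copies of $H$ per edge reaches the $r$-colourability threshold of the random $k$-uniform hypergraph. We also prove that it happens exactly at that point, for every $r$, if and only if $H$ satisfies Sidorenko's inequality.
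\end{abstract}

\maketitle

\section{Introduction}

For graphs $G$ and $H$ and an integer $r\ge2$, call $G$ \emph{$(H,r)$-Ramsey} if every colouring of $E(G)$ with $r$ colours has a monochromatic copy of $H$. Colouring vertices instead gives the vertex Ramsey property. When $G$ is random, either property can be studied at three levels of precision. One can ask for the order of magnitude of the threshold, whether the threshold is sharp, and where exactly it lies. This paper concerns the last question.

\subsection{Ramsey properties of random graphs}
For vertex colourings, the order of magnitude was found by \L uczak, Ruci\'nski and Voigt~\cite{LRV} and Kreuter~\cite{Kr}. Das, Morris and Treglown~\cite{DMT} found it in randomly perturbed graphs when one of two target graphs is a clique, and Calbet, Falgas-Ravry and Hyde~\cite{CFH} have since treated all targets. Sharpness is studied in~\cite{HHK}. For edge colourings, the order of magnitude is given by the following parameter.

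\begin{dfn}
The \emph{$2$-density} $m_2(H)$ is the maximum of $(e(F)-1)/(v(F)-2)$ over all $F\subseteq H$ with $v(F)\ge3$. If only $F=H$ attains it, then $H$ is \emph{strictly $2$-balanced}.
\end{dfn}

\begin{thm}[R\"odl and Ruci\'nski~\cite{RR93,RR95}]
Let $H$ contain a cycle and let $r\ge2$. There are $c_0,c_1>0$ such that with high probability (w.h.p.) $G(n,cn^{-1/m_2(H)})$ is not $(H,r)$-Ramsey if $c<c_0$, and is $(H,r)$-Ramsey if $c>c_1$.
\end{thm}

Friedgut, R\"odl, Ruci\'nski and Tetali~\cite{FRRT} showed that the threshold is sharp for triangles and two colours. After work of Schacht and Schulenburg~\cite{SS}, Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS} proved sharpness for every $r$ and a large class of strictly $2$-balanced graphs. These theorems place the transition at $c(n)n^{-1/m_2(H)}$ for an unknown bounded function $c(n)$. It is asked in~\cite{FKSS} whether $c(n)$ converges, and Conlon's survey~\cite{Con} lists the true form of the threshold as a wide open problem.

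\subsection{The threshold constant}
Let $\HH(M,\alpha)$ be the hypergraph with $M$ vertices and $\Po(\alpha M)$ uniformly random edges of size $k$. The least number of monochromatic edges in an $r$-colouring of its vertices is $(z(\alpha)+o(1))M$ w.h.p., for some function $z=z_{k,r}$; we recall the argument of~\cite{BGT} in Section~\ref{sec:hyp}. Set
\[\alpha_{k,r}:=\sup\{\alpha: z(\alpha)=0\}.\]
For $k\ge4$ this is the threshold for $r$-colourability of $\HH(M,\alpha)$, by Proposition~\ref{prop:hyp} below. The existence of that threshold for $r=2$ is due to Zakharov~\cite{Zak}. The first moment gives $\alpha_{k,r}\le r^{k-1}\ln r$, which is asymptotically tight for large $r$~\cite{DFG}, and $\alpha_{k,2}=2^{k-1}\ln2-O(1)$~\cite{AM}.

If $H$ is strictly $2$-balanced with $k$ edges, then $G(n,cn^{-1/m_2(H)})$ has about $2c^{k-1}/\aut(H)$ times as many copies of $H$ as edges. We therefore define
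\[c_{H,r}:=\left(\tfrac12\aut(H)\,\alpha_{k,r}\right)^{1/(k-1)}.\]
Recall that $H$ is \emph{Sidorenko} if $t(H,F)\ge t(K_2,F)^{k}$ for every graph $F$, where $t$ denotes homomorphism density. The same inequality then holds for all nonnegative symmetric kernels.

\begin{thm}\label{thm:main}
Let $H\ne K_3$ be a strictly $2$-balanced graph that contains a cycle, let $r\ge2$, and let $p=cn^{-1/m_2(H)}$ for a constant $c$.
\begin{enumerate}
\item[(i)] If $c<c_{H,r}$, then w.h.p.\ $G(n,p)$ is not $(H,r)$-Ramsey.
\item[(ii)] If $H$ is Sidorenko and $c>c_{H,r}$, then w.h.p.\ $G(n,p)$ is $(H,r)$-Ramsey.
\item[(iii)] If $H$ is not Sidorenko, then there is $\gamma>0$ such that, for all large $r$ and $c=r^\gamma c_{H,r}$, w.h.p.\ $G(n,p)$ is not $(H,r)$-Ramsey.
\end{enumerate}
\end{thm}

Thus $c_{H,r}$ is a lower bound for all these graphs, cliques included, and it is the true constant for every $r$ precisely when $H$ is Sidorenko. In particular, $c(n)$ converges for every strictly $2$-balanced Sidorenko graph. Sidorenko graphs include even cycles and complete bipartite graphs~\cite{Sid}, hypercubes~\cite{Hat}, and all bipartite graphs with a vertex joined to the whole opposite class~\cite{CFS}. A bipartite graph that is not Sidorenko was recently announced in~\cite{OAsid}.

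We also compare the two models above the threshold. Here the triangle is allowed.

\begin{thm}\label{thm:mult}
Let $H$ be strictly $2$-balanced and contain a cycle, let $p=cn^{-1/m_2(H)}$, and let $\alpha=2c^{k-1}/\aut(H)$. W.h.p.\ $G(n,p)$ has an $r$-colouring with at most $(z(\alpha)+o(1))p\binom n2$ monochromatic copies of $H$. If $H$ is Sidorenko, then w.h.p.\ this is optimal up to $o(pn^2)$.
\end{thm}

For vertex colourings, the least number of monochromatic copies was studied by Dandi, Gamarnik and Zhu~\cite{DGZ}.

\subsection{Some intuition for the proof}
Near the threshold, the copies of $H$ form a hypergraph on $E(G(n,p))$ that looks locally like $\HH(M,\alpha)$. Globally the two differ, because a colouring can depend on the vertices of $K_n$. Sidorenko's inequality says that such dependence never helps. For part (i) we must show that the extra structure never hurts, for any $H$.

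The inequality we want to use is H\"older's, $t(H,W)\le\int W^k$. Its right-hand side counts $k$-tuples of edges lying on a single pair of vertices, so we need to stack many edges on each pair. This is impossible in $G(n,p)$, since stacked edges would lie in the same few copies of $H$. We therefore first replace $G(n,p)$ by a graph in which each edge lies in many copies, only a few of which impose a constraint. We show that neither this change nor the stacking affects the free energy.

The comparison yields colourings with few monochromatic copies, and a second argument removes those that remain. We fix the colours of random edges one at a time. Allowing one more defective edge turns out to prolong the life of this process only slightly.

We use the interpolation method in the form of Bayati, Gamarnik and Tetali~\cite{BGT}. Bates and Sohn~\cite{BS} used a H\"older-type inequality to compare multi-species with single-species spin glasses. The capped survival time, and the comparison of short with long constraints in Proposition~\ref{prop:hyp}, follow Abbe and Montanari~\cite{AbM} and the recent proofs of the satisfiability conjecture~\cite{Car,OAsat}; see also~\cite{Pan}.

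\subsection{Notation}
Throughout, $H$ is strictly $2$-balanced, contains a cycle, and has $v$ vertices and $k$ edges. Such a graph is $2$-connected. We fix $c>0$ and put
\[p=cn^{-1/m_2(H)},\quad G=G(n,p),\quad N=p\tbinom n2,\quad \alpha=2c^{k-1}/\aut(H),\quad \lambda=k\alpha .\]
Note that $N/n$ is polynomially large. A \emph{copy} is a copy of $H$. A \emph{page} at a pair $y$ is a set of $k-1$ edges that forms a copy together with $y$. In expectation, $G$ has $(\alpha+o(1))N$ copies and $\lambda+o(1)$ pages at each pair. The letters $C$ and $\gamma$ denote positive constants whose values may change, and $\gamma$ depends only on $H$.

\subsection{Organisation of the paper}
Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:mult}, assuming a comparison with random hypergraphs (Theorem~\ref{thm:comp}). That comparison is established in Section~\ref{sec:comp}. Section~\ref{sec:conc} discusses what remains open.

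\section{Proof of the threshold}\label{sec:proof}

\subsection{Random hypergraphs}\label{sec:hyp}
An \emph{instance} $I$ consists of $V$ variables and a multiset of tuples of variables, called \emph{constraints}. For an $r$-colouring $\sigma$ of the variables, let $h(\sigma)$ be the number of monochromatic constraints, and let $h(I)=\min_\sigma h(\sigma)$. Fix $\beta\in(0,1)$, put $b=-\ln(1-\beta)$, and define
\[\Phi(I)=-\ln\Big(r^{-V}\sum_\sigma(1-\beta)^{h(\sigma)}\Big).\]
Adding a constraint increases $\Phi$ by at most $b$, and
\begin{equation}\label{eq:ground}
b\,h(I)\le\Phi(I)\le b\,h(I)+V\ln r .
\end{equation}
We write $\langle\cdot\rangle$ for the average over independent colourings $\sigma^1,\sigma^2,\dots$, each chosen with probability proportional to $(1-\beta)^{h(\sigma)}$.

\begin{lem}\label{lem:interp}
Let $I_0,I_1$ have the same $V$ variables, with constraints given by Poisson processes whose intensities $\mu_0,\mu_1$ have mass at most $CV$. Write $\mu_i(U)$ for the mass of the constraints contained in $U$. If $\mu_1(U)\le\mu_0(U)+\theta V$ for every $U$, then
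\[\E\Phi(I_1)\le\E\Phi(I_0)+V\sum_{\ell\ge1}\beta^\ell\min\{r^\ell\theta,C\}.\]
\end{lem}

\begin{proof}
For $a\in[r]^\ell$, let $U_a$ be the set of variables $u$ with $(\sigma^1(u),\dots,\sigma^\ell(u))=a$. By the series for the logarithm, adding a constraint $T$ increases $\Phi$ by $\sum_\ell\frac{\beta^\ell}{\ell}\langle\sum_a1[T\subseteq U_a]\rangle$. So, with intensity $q\mu_1+(1-q)\mu_0$, the derivative of $\E\Phi$ in $q$ is $\sum_\ell\frac{\beta^\ell}\ell\E\langle\sum_a(\mu_1(U_a)-\mu_0(U_a))\rangle$.
\end{proof}

Let $\HH(M,\alpha,\eta)$ have $M$ variables, $\Po(\alpha M)$ uniformly random $k$-tuples and $\Po(\eta M)$ uniformly random $(k-1)$-tuples. The latter are called \emph{short}. Only $O(1)$ tuples are expected to repeat a variable, so we may use sets instead when convenient. By Lemma~\ref{lem:interp} and Jensen's inequality, $\E\Phi(\HH(M,\alpha,\eta))$ is subadditive in $M$. Hence $\E\Phi/M$ has a limit $\varphi(\alpha,\eta)$. Letting $\beta\to1$ in~\eqref{eq:ground}, we see that $\E h/M$ has a limit $z(\alpha,\eta)=\lim_{\beta\to1}\varphi(\alpha,\eta)/b$. The variance of $h$ is $O(M)$ by the Efron--Stein inequality, and $z(\alpha)=z(\alpha,0)$.

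We will use two simple facts about survival times. First, if a process dies at rate at least $\kappa_s$ at time $s$, then the integral $A$ of $\kappa_s$ over its lifetime satisfies
\begin{equation}\label{eq:hazard}
\PP(A>y)\le e^{-y}.
\end{equation}
The second is the following lemma.

\begin{lem}\label{lem:sum}
Let $\tau_0\le\tau_1\le\cdots$ be random variables and $\mathcal E$ an event. Suppose that for all $y\ge1$ and $0\le t<N$ we have $(t+1)\PP(\mathcal E,\ \tau_{t+1}-\tau_t>y/N)\le CNy^{-1-\gamma}$. Then $\E[1_{\mathcal E}(\tau_t-\tau_0)]=O\big((t/N)^{\gamma/(1+\gamma)}\big)$ for $t\le N$.
\end{lem}

\begin{proof}
Integrating the hypothesis over $y\ge y_t:=(N/(t+1))^{1/(1+\gamma)}$ gives $\E[1_{\mathcal E}(\tau_{t+1}-\tau_t)]=O(y_t/N)$. Now sum over $t$.
\end{proof}

\begin{prop}\label{prop:hyp}
Let $k\ge4$ and $\alpha<\alpha_{k,r}$. Then $z(\alpha,\eta)=0$ for some $\eta>0$, and $\HH(M,\alpha)$ is w.h.p.\ $r$-colourable.
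\end{prop}

\begin{proof}
Fix $\alpha'\in(\alpha,\alpha_{k,r})$. Expose the short constraints and call their variables \emph{locked}. Let random $k$-sets arrive at rate $M$. A \emph{$t$-solution} deletes at most $t$ unlocked variables, with their constraints, and colours the rest with no monochromatic constraint. Let $\tau_t$ be the supremum of the times in $[\alpha,\alpha']$ at which there is a $t$-solution, or $\alpha$ if there are none.

Fix $t$ and an unlocked variable $x$, and let $I'$ be the process without $x$. Let $T_1,\dots,T_D$ be the sets that form a constraint with $x$ by time $\alpha'$. Given $D\sim\Po(k\alpha')$, they are uniform and independent of each other and of $I'$. For $Q\subseteq[D]$, let $I_Q$ be $I'$ with the constraints $T_i$, $i\in Q$, present from the start. Given $\Delta\in[1/M,\alpha']$, put $\Delta'=\Delta/(D+1)$. Call a $(k-1)$-set \emph{damaging} for $I_Q$ if adding it lowers $\tau_t$ by more than $\Delta'$. Let $\pi_Q$ be the proportion of damaging sets.

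While $I_Q$ has a $t$-solution, call a set \emph{fatal} if it is undeleted and monochromatic in every $t$-solution. The fatal sets are the subsets of certain disjoint classes. If the classes with at least $k$ elements have sizes $x_iM$, then $\sum x_i^{k-1}\le(\sum x_i^k)^{(k-2)/(k-1)}$ by H\"older's inequality. So if a proportion $\kappa$ of the $k$-sets are fatal, then the proportion of fatal $(k-1)$-sets is $O(\kappa^{(k-2)/(k-1)}+1/M)$. Each damaging set is fatal throughout the interval of length $\Delta'$ that ends at $\tau_t(I_Q)$. Since $2(k-2)/(k-1)\ge4/3$, inequality~\eqref{eq:hazard} gives
\[\E[\pi_Q^2\mid D]\le C(D+1)^2(M\Delta)^{-4/3}.\]

Now add $T_1,\dots,T_D$ to $I'$ in order, skipping any set that is damaging at its turn. If at most one is skipped, then every solution extends to $x$, and so $\tau_t>\tau_t(I')-\Delta$. The probability that $T_i$ and $T_j$ are the first two to be skipped is at most $\E[\pi_{[i-1]}\pi_{[j-1]\setminus\{i\}}]$. Hence $\PP(\tau_t(I')\ge\tau_t+\Delta)\le C(M\Delta)^{-4/3}$.

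If $\tau_{t+1}>\tau_t+\Delta$, then some solution at time $\tau_t+\Delta$ deletes exactly $t+1$ variables, and each of them has $\tau_t(I')\ge\tau_t+\Delta$. So Lemma~\ref{lem:sum} gives $\E(\tau_t-\tau_0)\le C(t/M)^{1/4}$, where $C$ does not depend on $\eta$.

A minimal non-colourable instance on $x$ variables has minimum degree at least two, so its constraints $T$ satisfy $\sum(|T|-1)\ge4x/3$. The expected number of $x$-sets spanning such a family is at most $\binom Mx(Cx/M)^{4x/3}$. So for small $\eta$, w.h.p.\ the locked variables span a colourable instance at time $\alpha'$. Take a colouring in which $o(M)$ of the $k$-sets are monochromatic. Delete the unlocked variables in these sets and in all sets containing a locked variable, and recolour the locked variables. This shows that w.h.p.\ $\tau_t=\alpha'$ for some $t\le C\eta M+o(M)$. Thus $\HH(M,\alpha,\eta)$ is colourable with probability at least $1-C\eta^{1/4}-o(1)$. Both claims follow, the first by the concentration of $h$.
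\end{proof}

\subsection{The comparison theorem and the 1-statement}
Fix $\eps\ge0$ and $L\in\mathbb N$. A random \emph{tag} is $\infty$ with probability $1-\eps$, and is otherwise uniform in $[L]$. A set of $k$ tagged variables \emph{imposes} one constraint. If its least tag is finite and occurs only once, this constraint consists of the other $k-1$ variables. Otherwise it is the whole set. Let $I_{\eps,L}$ be the instance whose variables are the edges of $G$, with independent tags, and whose constraints are those imposed by the copies in $G$. Write $I_0$ for the case $\eps=0$.

\begin{thm}\label{thm:comp}
We have $\limsup\E h(I_{\eps,L})/N\le z(\alpha,\lambda\eps)$. If $H$ is Sidorenko, then $\liminf\E h(I_0)/N\ge z(\alpha)$.
\end{thm}

We prove this in Section~\ref{sec:comp}. Changing one pair changes $h(I_0)$ by at most the number of pages at that pair, which has bounded second moment by Lemma~\ref{lem:chain}(b) below. So $h(I_0)$ has variance $O(N)$ by the Efron--Stein inequality, and Theorem~\ref{thm:mult} follows. If $c>c_{H,r}$, then $z(\alpha)>0$, which proves Theorem~\ref{thm:main}(ii).

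\subsection{Structure in $G(n,p)$}
For a graph $X$, let $\delta(X)=(e(X)-1)/m_2(H)-(v(X)-2)$. Then
\[n^{v(X)}p^{e(X)}=c^{e(X)-1}n^2p\cdot n^{-\delta(X)}\quad\text{and}\quad\delta(X\cup Y)=\delta(X)+\delta(Y)-\delta(X\cap Y).\]
Nonzero values of $\delta$ exceed $1/k$ in absolute value. We have $\delta(K_2)=\delta(H)=0$, and $\delta(F)<0$ for every proper subgraph $F$ of $H$ with at least three vertices.

A \emph{chain} is a graph built from a copy by adding further copies, each of which contains both an old edge and a new edge. A step is \emph{regular} if it uses only two old vertices. Regular steps leave $\delta$ unchanged, and irregular steps increase it by at least $1/k$. The next two lemmas adapt arguments of~\cite{RR93,NS}.

\begin{lem}\label{lem:chain}
\textup{(a)} If a copy $S$ meets a graph $X$ in one edge and no further vertex, then $S$ is the only copy in $X\cup S$ that is not in $X$.

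\textup{(b)} For $j\le\ln^2n$, the expected number of chains in $G$ that have $\delta\ge x$ and are built from at most $j$ copies is at most $NC^jn^{-x/2}$.
\end{lem}

\begin{proof}
(a) Let $y$ be the common edge. Any other such copy $S'$ has vertices on both sides of $y$, so it contains both ends of $y$. Then $0=\delta(S')=\delta(S'\cap X)+\delta((S'\cap S)\cup y)<0$, a contradiction.

(b) Rebuild the chain by going through its edges in order of appearance, adding the copies through each edge that still contribute something new. The edges at which copies are attached then form a nondecreasing sequence, for which there are at most $2^{(k+1)j}$ choices. Each regular step has $O(1)$ further choices and each irregular step has at most $(Cj)^v$. So the expectation is at most $NC^j\sum_i(Cj)^{vi}n^{-\max\{x,i/k\}}$.
\end{proof}

Two edges are \emph{adjacent} if they lie in a common copy. Distances and components of edge sets refer to this relation. Let $Q$ be a set of pairwise non-adjacent edges of $G$. An \emph{obstruction} for $Q$ is a minimal subgraph of $G$ that has no $r$-colouring without a monochromatic copy in which all its edges from $Q$ have colour $2$.

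\begin{lem}\label{lem:obs}
Let $k\ge4$. There is $K=K(H)\ge3$ such that w.h.p., for every $Q$, every obstruction with at most $n^\gamma$ edges meets $Q$ and is a chain of at most $K$ copies with $\delta>0$.
\end{lem}

\begin{proof}
An obstruction $X$ is a chain, and each of its edges outside $Q$ lies in at least two of its copies. We build $X$ in rounds. Call a regularly added copy a \emph{leaf} for as long as no later copy contains one of its new vertices. By Lemma~\ref{lem:chain}(a), the new edges of a leaf lie in no other copy of the current graph. At least two of them, say $u$ and $u'$, are outside $Q$.

If there is no leaf, a round consists of any one step. Otherwise we take a leaf and add a second copy through $u$. If that step is regular, we also add a second copy through $u'$. A round with only regular steps increases the number of leaves. Any other round decreases it by at most $v$. At the end there are no leaves, so a positive proportion of the rounds contain an irregular step. Hence $\delta(X)\ge\gamma'e(X)$ for some $\gamma'=\gamma'(H)>0$.

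The expected number of such graphs in $G$ with $j$ edges is at most $n^2(Cj^2n^{-\gamma'})^j$. The sum of this over $8/\gamma'<j\le n^{\gamma'/4}$ is $o(1)$, which bounds the size of $X$. Finally, w.h.p.\ every subgraph $X'$ of $G$ of bounded size has $e(X')\le m_2(H)v(X')$. A graph all of whose subgraphs satisfy this inequality is not $(H,2)$-Ramsey (\cite{RR93}; see also~\cite{NS}). So $X$ meets $Q$.
\end{proof}

We use the Kim--Vu inequality~\cite{KV} in the following form. Let $Y$ be a polynomial of bounded degree, with positive coefficients, in at most $n^2$ independent indicators. Suppose that its partial derivatives of positive order have expectation at most $E'$, and put $E=\max\{E',\E Y\}$. Then $|Y-\E Y|\le\sqrt{EE'}\ln^Cn$ with probability $1-n^{-\omega(1)}$. In particular, w.h.p.\ every pair has at most $\ln^Cn$ pages in $G$.

Call a graph $F$ \emph{sparse} if $\delta(F')<0$ for all $F'\subseteq F$ with $v(F')\ge3$. Given $m\in E(F)$, $A\subseteq E(F)-m$ and an ordered pair $y$, an \emph{extension} of $y$ is an injection $V(F)\to[n]$ that sends $m$ to $y$ and sends $A$ into $G$. Put $w_0=n^{v(F)-2}p^{|A|}$ and $\rho=n^{-1/(8ke(F))}$.

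\begin{lem}\label{lem:sample}
If $F$ is sparse, then w.h.p.\ every $y$ has $O(w_0)$ extensions, and the following holds. Give the extensions of $y$ any weights in $[0,1]$, with sum $w(y)$. Sample each edge of $G$ with probability $\rho$. Let $w'(y)$ be $\rho^{-|A|}$ times the weight of the extensions that send $A$ into the sample. Then $w'(y)$ has mean $w(y)$ and variance $O(n^{-1/4k}w_0w(y))$.
\end{lem}

\begin{proof}
Fixing the images of a nonempty set $S\subseteq A$ leaves $O(w_0n^{\delta(S+m)})=O(w_0n^{-1/k})$ extensions in expectation. By the Kim--Vu inequality, w.h.p.\ each $y$ has $O(w_0)$ extensions, and any one edge of $G$ lies in the image of $A$ under $O(w_0n^{-1/2k})$ of them. So the variance is $O(\rho^{-2|A|}n^{-1/2k}w_0w(y))$.
\end{proof}

The next lemma says that a small set of edges contains only a small share of the pages that meet it.

\begin{lem}\label{lem:gain}
Let $k\ge4$. W.h.p.\ every $U\subseteq G$ contains at most $Cn^2(|U|/N)^{1+\gamma}$ pages, counted over all pairs.
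\end{lem}

\begin{proof}
Fix an edge $e_0$ of $H$. The graph $F=H-e_0$ is sparse. It is connected, has at least four vertices and is not a star, so it has two disjoint edges. Put $x=|U|/N$; we may assume $n^{-2}\le x\le2$. For $A\subseteq E(F)$, let $T_A$ count the injections $V(H)\to[n]$ that send $A$ into $U$. We show by induction that $T_A\le Cn^vp^{|A|}x^{1+\gamma}$ whenever $A$ contains the two disjoint edges. This is clear for $|A|=2$, and the case $A=E(F)$ is the lemma.

To pass from $A$ to $A+m$, let $w(y)$ count the extensions of $y$ that send $A$ into $U$. Let $\zeta=x^{\gamma'}$, where $\gamma'\le\gamma/2$ is so small that $\zeta\ge n^{-1/8k}$. Call $y\in U$ \emph{heavy} if $w(y)\ge\zeta w_0$. Sample $U'\subseteq U$ as in Lemma~\ref{lem:sample}, and let $Y=\{y:w'(y)\ge\zeta w_0/2\}$. Each heavy edge lies in $Y$ with probability $1-o(1)$, and $\E|Y|\le2T_A/(\zeta w_0)$. So for some $U'$ with $|U'|\le10\rho|U|$, the set $Y$ contains half of the heavy edges and has size at most $Cn^2x^{1+\gamma}/\zeta$.

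Now $Y$ is determined by $U'$ and an integer threshold that is at most $n^v$, and $Y$ is empty if $U'$ is. By Chernoff's inequality and a union bound, w.h.p.\ every set $Y$ of this form satisfies $|G\cap Y|\le C(p|Y|+|U'|\ln^2n)$. Bounding the heavy and the other edges separately gives
\[T_{A+m}\le\zeta w_0\cdot2|U|+Cw_0N\big(x^{1+\gamma}/\zeta+x\rho\ln^2n\big)\le Cw_0Nx^{1+\gamma''}\]
for some $\gamma''>0$. As $w_0N=O(n^vp^{|A|+1})$, this completes the induction.
\end{proof}

\subsection{The 0-statement}
Here $k\ge4$ and $c<c_{H,r}$, so that $\alpha<\alpha_{k,r}$. Fix a small $\eps>0$ with $z(\alpha,\lambda\eps)=0$, using Proposition~\ref{prop:hyp}. A \emph{knot} is a chain of at most $K$ copies with $\delta>0$. Give each pair $u$ an independent uniform time $\xi_u\in[0,1]$. At time $s$, an edge $u$ of $G$ is
\begin{itemize}
\item \emph{marked} if $\xi_u\le s$;
\item \emph{pinned} if it is marked, lies in no knot, and has an earlier time than all adjacent edges;
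\item \emph{locked} if it is within distance $2$ of a marked edge or of an edge of a knot.
\end{itemize}
A \emph{$t$-solution} deletes at most $t$ unlocked edges and colours the rest, with no monochromatic copy and with every pinned edge in colour $2$. The pinned and locked sets grow with $s$, and depend only on $G$ and the marks made so far. Let $\tau_t$ be the supremum of the times in $[\eps/2,\eps]$ at which there is a $t$-solution, or $\eps/2$ if there are none. It suffices to show that w.h.p.\ $\tau_0>\eps/2$.

\begin{lem}\label{lem:start}
If $\eps$ is small enough, then for every $\zeta>0$, w.h.p.\ $\tau_{\lfloor\zeta N\rfloor}=\eps$.
\end{lem}

\begin{proof}
We work at time $\eps$, and first bound the components of the set of locked edges. Each locked edge has a \emph{witness}, a marked edge or a knot, which lies entirely within distance $K+2$ of it. Given a locked edge $u$, take a maximal set $W\ni u$ in its component whose pairwise distances exceed $2K+4$. Suppose $|W|\ge w\ge2$. Then $u$ lies in a chain $X$ of $O(w)$ copies that contains $w$ edge-disjoint witnesses.

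If $X$ contains $i$ edge-disjoint knots, then $\delta(X)\ge i/k$. To see this, build $X$ copy by copy, adding each of these knots in full as soon as one of its edges appears. At that moment the knot meets the current graph in a subgraph of one copy, containing an edge, together with isolated vertices. This intersection has $\delta\le0$, so $\delta$ grows by at least $1/k$.

By Lemma~\ref{lem:chain}(b), for $w\le3\log_2n$ the expected number of such $u$ is therefore at most $NC^w(\eps^{w/2}+n^{-w/4k})\le N2^{-w}$. This has two consequences. First, the expected number of edges in components of diameter more than $R$ is at most $\theta_RN$, where $\theta_R\to0$ as $R\to\infty$. Second, w.h.p.\ every component is covered by $O(\ln n)$ balls of bounded radius, and so has at most $\ln^Cn$ edges. The pinned edges are pairwise non-adjacent and avoid all knots. So by Lemma~\ref{lem:obs}, every component has a valid colouring.

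Next, tag each marked edge $u$ by $\lceil L\xi_u/\eps\rceil$. By Theorem~\ref{thm:comp}, w.h.p.\ some colouring violates $o(N)$ constraints of $I_{\eps,L}$. Change the colour of every pinned edge to $2$. A copy that is now monochromatic either had its constraint violated, or has two equal finite tags. In expectation there are $O(N/L)$ copies of the second kind. Letting $L\to\infty$ slowly, we obtain w.h.p.\ a colouring that respects the pinned edges and in which the set $Y$ of edges in monochromatic copies has size $o(N)$.

Recolour validly the components that meet $Y$. Delete the unlocked edges that lie in $Y$ or are adjacent to one of these components. The result is a solution. Each deleted edge is within distance $R+1$ of $Y$, or is adjacent to a component of diameter more than $R$. By Lemma~\ref{lem:chain}(b), balls of any fixed radius have bounded mean size, so bounded neighbourhoods of $o(N)$ edges have $o(N)$ edges w.h.p. Letting $R\to\infty$ slowly, we see that w.h.p.\ only $o(N)$ edges are deleted.
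\end{proof}

Let $\mathcal E$ be the event of Lemma~\ref{lem:gain}. Note that it passes to subgraphs.

\begin{lem}\label{lem:delay}
For all $t\ge0$ and $y\ge1$ we have $(t+1)\PP(\mathcal E,\ \tau_{t+1}-\tau_t>y/N)\le CNy^{-1-\gamma}$.
\end{lem}

\begin{proof}
Put $\Delta=y/N$, $D_1=\lceil\theta\ln(2y)\rceil$ and $\Delta'=\Delta/(D_1+1)$, where $\theta>0$ is a small constant. Call an unmarked edge \emph{fatal} at a given time if there is then a $t$-solution, but there would be none if the edge were marked at that time. Let $U(G,\xi)$ be the set of edges that are fatal for a total time of at least $\Delta'$ during $[\eps/2,\eps]$. Unmarked edges become marked at rate at least $1$. So~\eqref{eq:hazard} gives, for every fixed graph,
\begin{equation}\label{eq:U}
\PP(|U|>x/\Delta')\le e^{-x}.
\end{equation}

Suppose that $\tau_{t+1}>s:=\tau_t+\Delta$. Some solution at time $s$ then deletes exactly $t+1$ edges. Let $e$ be one of them, with pages $T_1,\dots,T_D$. As $e$ is unlocked, $G$ and $G'=G-e$ have the same knots, and the same pinned and locked edges up to time $s$. So $G'$ has a $t$-solution at time $s$. Since $e$ lies in no knot, its pages are disjoint. For the same reason, and by Lemma~\ref{lem:chain}(a), edges from different pages are not adjacent in $G'$. The expected number of edges with more than $D_1$ disjoint pages is at most $N(2\lambda)^{D_1}/D_1!\le CNy^{-2}$. We may therefore restrict attention to $D\le D_1$.

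Give each pair a second independent time, uniform in $[0,\eps/2]$. For a set $Q$, let $\xi^Q$ use the second times on $Q$ and the original times elsewhere. Suppose $Q$ consists of at most one edge from each page. No edge within distance $2$ of $e$ is marked or in a knot at time $s$. So, in $(G',\xi^Q)$ and during $[\eps/2,s]$, the edges of $Q$ are pinned, and all edges that were pinned or locked before remain so.

Put $s_j=s-j\Delta'$. We try to choose $u_j\in T_j$, for $j=1,\dots,D$ in turn, so that $(G',\xi^{\{u_1,\dots,u_j\}})$ has a $t$-solution at time $s_j$. If we succeeded, then giving $e$ colour $1$ would yield a $t$-solution of $(G,\xi)$ at time $s_D>\tau_t$, which is impossible. So we fail at some step $j$. With $Q=\{u_1,\dots,u_{j-1}\}$, every edge of $T_j$ is then fatal in $(G',\xi^Q)$ throughout $[s_j,s_{j-1}]$. Hence $T_j\subseteq U(G',\xi^Q)$.

We now count the edges $e$ for which such $Q$ and $T_j$ exist. Given $G'$ and $e$, there are at most $k^{D_1}$ choices for $Q$. The law of $\xi^Q$ has density at most $(2/\eps)^{D_1}$ with respect to that of $\xi$. Removing $e$ from the graph changes probabilities by a factor $p/(1-p)$. So, on $\mathcal E$, the expected number of such edges is at most
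\[2p\,(2k/\eps)^{D_1}\,\E\big[1_{\mathcal E}\cdot\#\{\text{pages contained in }U(G,\xi)\}\big]\le CN(2k/\eps)^{D_1}(N\Delta')^{-1-\gamma},\]
by Lemma~\ref{lem:gain} and~\eqref{eq:U}. For small $\theta$ this is at most $CNy^{-1-\gamma/2}$. The event in the lemma provides $t+1$ edges $e$, so the lemma follows.
\end{proof}

By Lemmas~\ref{lem:sum}, \ref{lem:start} and~\ref{lem:delay}, we have $\PP(\tau_0=\eps/2)\le C\zeta^\gamma+o(1)$ for every $\zeta>0$, where $C$ does not depend on $\zeta$. This proves Theorem~\ref{thm:main}(i).

\subsection{Graphs that are not Sidorenko}
We now prove Theorem~\ref{thm:main}(iii). Choose a graph $F_0$ and $\gamma_0\in(0,1]$ with $t(H,F_0)\le t(K_2,F_0)^{k+\gamma_0}$, where $0<t(K_2,F_0)<1$. A tensor power $F$ of $F_0$ with edge density $\varrho$ has $t(H,F)\le\varrho^{k+\gamma_0}$. For each edge of $F$, add up the $2k$ densities of $H$ rooted at that edge. Delete the edges for which this sum exceeds $4k\varrho^{k-1+\gamma_0}$. The remaining graph $F'$ has density at least $\varrho/2$.

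Let $s=\lceil4k\varrho^{-1}\ln(1/\varrho)\rceil$, and label $[n]$ as evenly as possible by $V(F')^s$. Put a pair in part $i$ if $i$ is the first coordinate in which its labels are adjacent in $F'$, and in part $0$ if there is no such coordinate. Part $0$ has density at most $\varrho^{2k}+o(1)$. Every edge of $H$ is disjoint from some other edge, since otherwise $H$ would consist of triangles on a common edge. Hence each pair lies in at most $5k\varrho^{k-1+\gamma_0}n^{v-2}$ copies within its own part.

Let $c^{k-1}=\theta\varrho^{-(k-1+\gamma_0)}$, where $\theta=\theta(H)$ is small. Count chains within a part as in Lemma~\ref{lem:chain}(b). A regular step now contributes a factor of at most $5k\theta$, and an irregular one a factor $o(1)$. So the expected number of chains with $j=\lceil3\log_2n\rceil$ steps is $O(n^22^{-j})$. Thus w.h.p., within each part, all components of $G$ have $O(\ln n)$ edges. By Lemma~\ref{lem:obs} with $Q=\emptyset$, two colours suffice for each part.

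For large $r$ we can choose the power so that $2s+2\le r$ and $\varrho^{-1}=\Omega(r/\ln r)$. Then $c^{k-1}\ge r^{k-1+\gamma_0/2}$, whereas $c_{H,r}^{k-1}=O(r^{k-1}\ln r)$. This proves (iii).

\section{Comparison with random hypergraphs}\label{sec:comp}

This section proves Theorem~\ref{thm:comp}. We regard $\beta$, $\eps$ and $L$ as fixed. Suppose that we add a variable and $D$ constraints to an instance. Let $w(\sigma)$ be the average, over the colours of the new variable, of $(1-\beta)^j$, where $j$ is the number of new constraints that are monochromatic. Then $\Phi$ increases by
\begin{equation}\label{eq:var}
-\ln\langle w\rangle=\sum_{\ell\ge1}\frac1\ell\Big\langle\prod_{i\le\ell}\big(1-w(\sigma^i)\big)\Big\rangle .
\end{equation}
The $\ell$th product is at most $(1-(1-\beta)^D)^\ell$, and these bounds contribute $bD$ in total. So if $D$ has bounded second moment, then we may truncate both $D$ and $\ell$ with an arbitrarily small error.

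\subsection{Counting pages}
Let $G^+=G(n,C_0p)$ for a constant $C_0$. Lemmas~\ref{lem:chain} and~\ref{lem:sample} apply to $G^+$. A \emph{kernel} is a bounded nonnegative function on $[n]^2$, and $\|W\|_\square$ is the maximum of $n^{-2}|\sum_{S\times S'}W|$ over $S,S'\subseteq[n]$. A kernel $W$ is a \emph{model} for a set of pairs $U$ if $\|1_U/p-W\|_\square=o(1)$.

We use the sparse weak regularity lemma (see~\cite{FK,CFZ}) in the following form. If a graph has the constant model $\theta$, then the classes of any partition of it into boundedly many parts have models that add up to $\theta$ and are step functions with at most $\ln n$ steps. The error $o(1)$ is uniform over partitions. After rounding their values, the step functions with at most $\sqrt n$ steps form a family of size $e^{o(N)}$.

The following counting lemma is in the spirit of~\cite{CGSS}. We give a proof because we need a two-sided version for graphs that are not strictly balanced.

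\begin{lem}\label{lem:count}
Let $F$ be sparse, let $A\subseteq E(F)$, and let $\mathcal K$ be a deterministic family of $e^{o(N)}$ uniformly bounded kernels. W.h.p.\ the following holds uniformly. Suppose $W_e\in\mathcal K$ for all $e\in E(F)$, and that for $e\in A$ the kernel $W_e$ is a model for a set $U_e$ of ordered edges of $G^+$. Then replacing $W_e$ by $1_{U_e}/p$, for all $e\in A$, changes the mean of $\prod_eW_e$ over injections $V(F)\to[n]$ by $o(1)$.
\end{lem}

\begin{proof}
We use induction on $|A|$, for all families $\mathcal K$. Fix $m\in A$. Let $w^*(y)$ be the mean of $\prod_{e\ne m}W_e$ over the injections that send $m$ to $y$. Let $w(y)$ be the same mean after the replacements in $A-m$. By Lemma~\ref{lem:sample}, $w$ is bounded. The same lemma gives a sample of $O(\rho N)$ edges for which the estimate $w'$, truncated at this bound, is within $o(1)$ of $w$ on average over all pairs, and also on average over $G^+$.

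The function $w'-w^*$ is determined by the kernels and by the intersections of the sample with the sets $U_e$. So it belongs to a deterministic family of size $e^{o(N)}$. Apply the induction hypothesis to $A-m$, with $W_m$ replaced by the indicator of $\{w'>w^*\}$ and then by that of its complement. This shows that $|w'-w^*|$ has mean $o(1)$ over all pairs. By Chernoff's inequality and a union bound over the family, it also has mean $o(1)$ over $G^+$.

We may thus replace $w$ by $w^*$ in the mean of $w1_{U_m}/p$. Up to $O(1/n)$, the function $w^*(x,x')$ is an average of bounded products $f(x)g(x')$. So we may then replace $1_{U_m}/p$ by $W_m$.
\end{proof}

Suppose that a subgraph of $G^+$ is coloured with boundedly many colours, and that the colour classes have step models $W_a$. The \emph{type} of a page is the multiset of its colours. Let $X_\omega(y)$ be the number of pages of type $\omega$ at $y$. Let $\lambda_\omega(y)$ be the expected number of such pages when each pair $e$ independently receives colour $a$ with probability $pW_a(e)$. Write $X(y)$ and $\boldsymbol\lambda(y)$ for the corresponding vectors.

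\begin{lem}\label{lem:poisson}
Let $\Psi$ be bounded and continuous. W.h.p., uniformly over coloured subgraphs, their models and sets $S,S'\subseteq[n]$,
\[\E_y\big[1_{S\times S'}(y)\Psi(X(y),\boldsymbol\lambda(y))\big]=\E_y\big[1_{S\times S'}(y)\Psi(\Po(\boldsymbol\lambda(y)),\boldsymbol\lambda(y))\big]+o(1),\]
where $y$ is a uniformly random pair and the Poisson coordinates are independent.
\end{lem}

\begin{proof}
A \emph{book} is a union of pages at a pair $y$ that share no vertex outside $y$. Books are sparse. Indeed, if a subgraph contains both ends of $y$, then adding $y$ to it gives subgraphs of $H$ glued along an edge, a graph with $\delta\le0$. Any other subgraph consists of proper subgraphs of $H$ that share at most one vertex.

Consider a mixed moment that is factorial in $X$ and ordinary in $\boldsymbol\lambda$. Tuples of distinct pages that overlap outside $y$ contribute $o(1)$, by Lemma~\ref{lem:chain}. The rest is a sum of densities of books, in which some pages carry colour classes and the others carry kernels. The factor $1_{S\times S'}$ can be absorbed into two of the edges. By Lemma~\ref{lem:count}, this moment agrees with the corresponding Poisson moment up to $o(1)$. As $\boldsymbol\lambda$ is bounded, every limit of the Poisson laws is determined by its moments. The lemma follows by passing to subsequences.
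\end{proof}

\subsection{Spreading out the constraints}
A \emph{host} is a $k$-uniform hypergraph $\Gamma$, with nonnegative edge weights $\wt$, in which any two edges share at most one vertex and all weighted degrees are at most $\lambda$. The instance $I(\Gamma)$ has one tagged variable for each vertex. Each edge $T$ of $\Gamma$ imposes its constraint $\Po(\wt(T))$ times.

\begin{prop}\label{prop:host}
For every $\theta>0$ there is a random host $\Gamma$, with all weights at most $\theta$, such that $|\E\Phi(I(\Gamma))-\E\Phi(I_{\eps,L})|\le\theta N$ for large $n$. W.h.p.\ it has $(1+o(1))N$ vertices. If $H$ is Sidorenko, then w.h.p.\ every vertex set $U$ spans weight at least $\alpha N(|U|/N)^k-\theta N$.
\end{prop}

\begin{proof}
We choose $\zeta$ small, then $J$ large, and then $P$ large.

\emph{Layers.} Form $J$ \emph{ordinary} layers, each of which places $\Po(p/J)$ tagged variables on every pair. For each variable and each of its pages that consists of variables from earlier layers, the resulting copy imposes its constraint. Compared with $I_{\eps,L}$, we lose essentially only the copies whose last layer occurs twice. So $\E\Phi$ changes by $O(N/J)$. Here and below, pairs carrying several variables affect only $o(N)$ constraints and the pages at $o(n^2)$ pairs, and we ignore them.

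Put $\lambda_j=\lambda((j-1)/J)^{k-1}$ and, for $j\ge2$, $\pi_j=\PP(\Po(\lambda_j)=P)$. Call a pair \emph{eligible} for layer $j$ if it has exactly $P$ pages in the earlier layers. A \emph{boosted} layer $j$ places $\Po(p/(J\pi_j))$ tagged variables on each eligible pair. For each such variable, each of its $P$ copies imposes its constraint $\Po(\lambda_j/P)$ times.

We boost the layers $2,\dots,J$ in this order. At every stage, the variables lie in a graph $G^+$ with $C_0$ depending on $J$ and $P$. W.h.p.\ every layer has the constant model $1/J$. Indeed, if this holds for the earlier layers, then Lemma~\ref{lem:poisson} shows that the indicator of the eligible pairs is $o(1)$-close to $\pi_j$ in cut norm. Layer $j$ is a random sample of $\Theta(N)\gg n$ of these pairs, so the claim follows from Chernoff's inequality.

\emph{Boosting one layer.} Let layer $j$ contain ordinary variables at $1-s$ times their rate, and boosted ones at $s$ times theirs. The later layers are still ordinary, so their positions do not depend on layer $j$. The derivative of $\E\Phi$ in $s$ is therefore
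\begin{equation}\label{eq:boost}
\frac NJ\,\E\,\E_y\Big[\pi_j^{-1}1[y\text{ is eligible}]\,\Delta_{\rm b}(y)-\Delta_{\rm o}(y)\Big],
\end{equation}
where $\Delta_{\rm b}(y)$ and $\Delta_{\rm o}(y)$ are the increases in $\Phi$ caused by adding a boosted or an ordinary variable at $y$. The new constraints come from two kinds of pages at $y$. \emph{Backward} pages lie in the earlier layers. In \emph{forward} pages, the last layer is later than $j$ and occurs once.

Expand both increases by~\eqref{eq:var}, truncate, and fix $\sigma^1,\dots,\sigma^\ell$. Colour each variable by its layer, its tag and its $\ell$ colours. Choose models that add up to $1/J$ in each layer. After averaging over the new tag and the multiplicities, the $\ell$th product is a bounded function of $X(y)$. By Lemma~\ref{lem:poisson}, we may replace $X(y)$ by $\Po(\boldsymbol\lambda(y))$.

The forward types are now independent of the backward types, and have the same law in both terms of~\eqref{eq:boost}. The backward intensities add up to $\lambda_j+o(1)$ for every $y$. So the ordinary variable receives $\Po(\lambda_j)$ independent backward types, each with law proportional to $\lambda_\omega(y)$. In the boosted term, the factor $\pi_j^{-1}1[y\text{ is eligible}]$ amounts to conditioning on there being exactly $P$ backward pages. These have independent types with the same law, and the variable makes $\Po(\lambda_j)$ draws from them with replacement.

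The two experiments can be coupled so that they agree unless some page is drawn twice. The total number $D$ of new constraints is Poisson with mean at most $\lambda+o(1)$. By the remark after~\eqref{eq:var}, the expectation in~\eqref{eq:boost} is at most $b\,\E[D;\text{ some page is drawn twice}]+o(1)=O(1/P)$ in absolute value. Hence boosting all the layers changes $\E\Phi$ by $O(N/P)$.

\emph{The host.} Let $\Gamma'$ be the hypergraph whose vertices are the final variables. Its edges are the $P$ copies of each variable in a layer $j\ge2$, with weight $\lambda_j/P$. The tags are independent of $\Gamma'$, and the final instance is $I(\Gamma')$. For a set $U$ of variables, take a model with values in $[0,1/J]$ for its part in each layer, and let $W$ be the sum of these models. We claim that w.h.p., for all $U$ and $i$, the edges of $\Gamma'$ with exactly $i$ variables in $U$ have total weight
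\begin{equation}\label{eq:hostcount}
\alpha Nq_i(W)\pm O(\zeta+1/J)N .
\end{equation}
Here $q_i(W)$ is the probability that a random copy in $K_n$ has exactly $i$ selected edges, when each pair $e$ is selected independently with probability $W(e)$.

To see this, condition on the layers before $j$, and colour their variables by membership of $U$. Call an eligible pair $y$ \emph{atypical} if $|X_\omega(y)/P-\lambda_\omega(y)/\lambda_j|>\zeta$ for some $\omega$. By Lemma~\ref{lem:poisson} and Hoeffding's inequality, the proportion of atypical eligible pairs is at most $2ke^{-\zeta^2P}+o(1)$. So for large $P$, layer $j$ has more than $\zeta N/J$ variables on atypical pairs with probability at most $8^{-N}$. There are at most $4^N$ colourings, so w.h.p.\ this happens for none of them.

Thus, up to a total error of $O(\zeta N/J)$, a variable of layer $j$ at $y$ has backward weight $\lambda_\omega(y)$ of each type $\omega$. Since $\lambda_\omega$ is, up to $o(1)$, an average of bounded product functions, we may sum it over the variables of layer $j$ inside or outside $U$ using their models. Summing over $j$ accounts for all assignments of layers to the edges of a copy in which the last layer occurs once. The other assignments have probability $O(1/J)$. This proves~\eqref{eq:hostcount}.

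By~\eqref{eq:hostcount}, the weighted degrees in any set $U$ add up to at most $\lambda|U|+O(\zeta+1/J)N$. So we can make all weighted degrees at most $\lambda$ by removing total weight $O(\zeta+1/J)N$. By Lemma~\ref{lem:chain}(b), only $o(N)$ edges share two vertices with another edge, and we remove these too. Let $\Gamma$ be the result. If $H$ is Sidorenko, then $q_k(W)\ge(|U|/N)^k-o(1)$, which gives the last assertion.
\end{proof}

\subsection{Stacking the variables}
We now show that a host with small weights is never substantially harder to colour than a random hypergraph.

\begin{prop}\label{prop:stack}
For all $M\ge2$ and $\zeta>0$ there is $\theta>0$ such that every host $\Gamma$ with weights at most $\theta$ and sufficiently many vertices $V$ satisfies
\[\E\Phi(I(\Gamma))/V\le\E\Phi(\HH(M,\alpha,\lambda\eps))/M+\zeta .\]
\end{prop}

\begin{proof}
Let $\pi$ be a distribution on $\{0,\dots,M\}$ with mean $1$. Place $\nu_u$ tagged variables on each vertex $u$, where the $\nu_u$ are independent with law $\pi$. For each edge $T$ and each choice of one variable on each of its vertices, impose the constraint $\Po(\wt(T))$ times. Let $\Phi(\pi)$ be the expected value of $\Phi$. The point mass at $1$ gives $I(\Gamma)$. We first show that $\Phi(\pi)$ barely depends on $\pi$.

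Let $\Delta(u)$ be the expected increase in $\Phi$ when one more variable is placed on $u$, given the current instance. If all $\pi_i$ are positive, put
\[\Delta_i=\sum_u\big(\E[\Phi\mid\nu_u=i+1]-\E[\Phi\mid\nu_u=i]\big)=\frac1{\pi_i}\E\sum_{u:\,\nu_u=i}\Delta(u).\]
The derivative of $\Phi(\pi)$ in a direction that preserves the mean is a linear combination of the $\Delta_i$ whose coefficients add up to zero. Also $\Delta_i=O(V)$. So it suffices to show that $\Delta_i$ is close to $\E\sum_u\Delta(u)$ whenever $\pi$ is bounded away from the boundary.

Use~\eqref{eq:var}, and fix $\ell$ and $\sigma^1,\dots,\sigma^\ell$. The \emph{data} at a vertex is the list of the tags and the $\ell$ colours of its variables. Classify the possible new constraints at $u$ by the tags and colours of the other $k-1$ variables, and let $\mu(u)$ be the vector of their intensities. The expected $\ell$th product equals $\Psi(\mu(u))$ for a function $\Psi$ with values in $[0,1]$ that is Lipschitz in the $\ell^1$-norm.

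Sample each vertex with probability $\varrho=\theta^{1/2k}$. Estimate $\mu(u)$ by $\mu'(u)$, which uses only the edges through $u$ whose other vertices are sampled, rescaled by $\varrho^{-(k-1)}$. These edges are disjoint outside $u$, so each coordinate of $\mu'(u)$ has variance $O(\theta\varrho^{-k})=O(\theta^{1/2})$. Hence some sample of size at most $2\varrho V$ gives $\sum_u\|\mu'(u)-\mu(u)\|_1=O(\theta^{1/4}V)$.

The function $\mu'$ is determined by the sample and its data. So it lies in a deterministic family of size $\exp(O(\varrho\ln(1/\varrho)V))$. By Hoeffding's inequality and a union bound, w.h.p.\ every member of this family satisfies
\[\Big|\sum_u(1[\nu_u=i]-\pi_i)\Psi(\mu'(u))\Big|\le\varrho^{1/3}V.\]
So $|\Delta_i-\E\sum_u\Delta(u)|/V$ is as small as we wish once $\theta$ is small and $V$ is large. Let $\pi^*$ be the law on $\{0,M\}$ with mean $1$. Integrating along a path through laws of full support, we obtain $\E\Phi(I(\Gamma))\le\Phi(\pi^*)+\zeta V/2$.

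Under $\pi^*$, the variables form \emph{stacks} of size $M$. Condition on the occupied vertices and on the tags. Let $g(u)$ be the proportion of finite tags in stack $u$. For a set $U$ of variables, let $f(u)$ be the proportion of stack $u$ that lies in $U$. The intensity of the constraints contained in $U$ is at most
\[M^k\sum_T\wt(T)\Big(\prod_{u\in T}f(u)+\sum_{u'\in T}g(u')\prod_{u\in T-u'}f(u)\Big)\le\sum_u\big(a_uf(u)^k+a'_uf(u)^{k-1}\big).\]
Here $T$ ranges over the fully occupied edges, the inequality is that of the arithmetic and geometric means, and
\[a_u=\frac{M^k}k\sum_{T\ni u}\wt(T),\qquad a'_u=\frac{M^k}{k-1}\sum_{T\ni u}\wt(T)\sum_{u'\in T-u}g(u').\]
By Lemma~\ref{lem:interp}, $\E\Phi$ does not decrease if we replace all the constraints by $\Po(a_u)$ random $k$-tuples and $\Po(a_u')$ random $(k-1)$-tuples inside each stack $u$.

Given that $u$ is occupied, we have $\E a_u\le\lambda M/k=\alpha M$ and $\E a_u'\le\lambda\eps M$. Both variances are $O(\theta)$. The stacks now form disjoint instances, and there are $V/M$ of them in expectation. So $\Phi(\pi^*)\le(V/M)\,\E\Phi(\HH(M,\alpha,\lambda\eps))+O(\theta^{1/2}V)$, as required.
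\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Combine Propositions~\ref{prop:host} and~\ref{prop:stack}, letting $\theta\to0$ and then $M\to\infty$. This gives $\limsup\E\Phi(I_{\eps,L})/N\le\varphi(\alpha,\lambda\eps)$.

Now let $H$ be Sidorenko and $\eps=0$. Apply Lemma~\ref{lem:interp} with $I_0=I(\Gamma)$, and with $I_1$ the random hypergraph of density $\alpha$ on the same variables. By the last assertion of Proposition~\ref{prop:host}, its hypothesis holds w.h.p.\ with error $2\theta$. Letting $\theta\to0$ shows that the Ramsey instance has $\liminf\E\Phi/N\ge\varphi(\alpha,0)$.

Both statements now follow from~\eqref{eq:ground}, on dividing by $b$ and letting $\beta\to1$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

We have found the constant in the random Ramsey theorem for all strictly $2$-balanced Sidorenko graphs. For the remaining strictly $2$-balanced graphs we prove only lower bounds, and we do not show that $c(n)$ converges. For a fixed $r$, the bound $c_{H,r}$ may still be the truth when $H$ is not Sidorenko. The graph would then have to be \emph{$r$-common} in a suitable sense, meaning that random colourings essentially minimise its monochromatic density. Our proof of the $1$-statement needs more than this, because it applies an inequality to the common refinement of arbitrarily many colourings.

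For triangles, Theorem~\ref{thm:mult} shows that $G(n,c/\sqrt n)$ can be coloured with $o(n^{3/2})$ monochromatic triangles when $c^2<3\alpha_{3,r}$. Our argument does not remove these last triangles. A page is then a path with two edges, and Lemma~\ref{lem:gain} fails for unions of stars. The exponent in Proposition~\ref{prop:hyp} is also too weak when $k=3$. It would be particularly interesting to know whether $\sqrt{3\alpha_{3,2}/n}$ is the threshold for two colours.

\begin{thebibliography}{99}

\bibitem{AbM} E. Abbe and A. Montanari, \emph{On the concentration of the number of solutions of random satisfiability formulas}, Random Structures Algorithms 45 (2014), 362--382.

\bibitem{AM} D. Achlioptas and C. Moore, \emph{Random $k$-SAT: two moments suffice to cross a sharp threshold}, SIAM J. Comput. 36 (2006), 740--762.

\bibitem{BS} E. Bates and Y. Sohn, \emph{Balanced multi-species spin glasses}, preprint (2025).

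\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali, \emph{Combinatorial approach to the interpolation method and scaling limits in sparse random graphs}, Ann. Probab. 41 (2013), 4080--4115.

\bibitem{CFH} A. Calbet, V. Falgas-Ravry and J. Hyde, \emph{The threshold for the asymmetric vertex-Ramsey property in randomly perturbed graphs}, arXiv:2606.30548.

\bibitem{Car} G. Carenini, \emph{A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture}, ECCC TR26-229 (2026).

\bibitem{Con} D. Conlon, \emph{Combinatorial theorems relative to sparse sets}, arXiv:2608.01525.

\bibitem{CFS} D. Conlon, J. Fox and B. Sudakov, \emph{An approximate version of Sidorenko's conjecture}, Geom. Funct. Anal. 20 (2010), 1354--1366.

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{The Green--Tao theorem: an exposition}, EMS Surv. Math. Sci. 1 (2014), 249--282.

\bibitem{CGSS} D. Conlon, W. T. Gowers, W. Samotij and M. Schacht, \emph{On the K\L R conjecture in random graphs}, Israel J. Math. 203 (2014), 535--580.

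\bibitem{DGZ} Y. Dandi, D. Gamarnik and H. Zhu, \emph{Minimum number of monochromatic subgraphs of a random graph}, arXiv:2602.03774.

\bibitem{DMT} S. Das, P. Morris and A. Treglown, \emph{Vertex Ramsey properties of randomly perturbed graphs}, Random Structures Algorithms 57 (2020); arXiv:1910.00136.

\bibitem{DFG} M. Dyer, A. Frieze and C. Greenhill, \emph{On the chromatic number of a random hypergraph}, J. Combin. Theory Ser. B 113 (2015), 68--122.

\bibitem{FKSS} E. Friedgut, E. Kuperwasser, W. Samotij and M. Schacht, \emph{Sharp thresholds for Ramsey properties}, arXiv:2207.13982.

\bibitem{FRRT} E. Friedgut, V. R\"odl, A. Ruci\'nski and P. Tetali, \emph{A sharp threshold for random graphs with a monochromatic triangle in every edge coloring}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem{FK} A. Frieze and R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica 19 (1999), 175--220.

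\bibitem{HHK} R. Hancock, J. Hyde and M. Kupperschmitt, \emph{Sharp asymmetric vertex-Ramsey properties of graphs}, arXiv:2610.32677.

\bibitem{Hat} H. Hatami, \emph{Graph norms and Sidorenko's conjecture}, Israel J. Math. 175 (2010), 125--150.

\bibitem{KV} J. H. Kim and V. H. Vu, \emph{Concentration of multivariate polynomials and its applications}, Combinatorica 20 (2000), 417--434.

\bibitem{Kr} B. Kreuter, \emph{Threshold functions for asymmetric Ramsey properties with respect to vertex colorings}, Random Structures Algorithms 9 (1996), 335--348.

\bibitem{LRV} T. \L uczak, A. Ruci\'nski and B. Voigt, \emph{Ramsey properties of random graphs}, J. Combin. Theory Ser. B 56 (1992), 55--68.

\bibitem{NS} R. Nenadov and A. Steger, \emph{A short proof of the random Ramsey theorem}, Combin. Probab. Comput. 25 (2016), 130--144.

\bibitem{OAsid} OpenAI, \emph{A counterexample to Sidorenko's conjecture}, preprint, github.com/openai/math (2026).

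\bibitem{OAsat} OpenAI, \emph{A limiting satisfiability threshold for every fixed clause size}, preprint, github.com/openai/math (2026).

\bibitem{Pan} D. Panchenko, \emph{The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula}, arXiv:2611.35973.

\bibitem{RR93} V. R\"odl and A. Ruci\'nski, \emph{Lower bounds on probability thresholds for Ramsey properties}, in: Combinatorics, Paul Erd\H os is Eighty, Vol.~1, Bolyai Soc. Math. Stud. (1993), 317--346.

\bibitem{RR95} V. R\"odl and A. Ruci\'nski, \emph{Threshold functions for Ramsey properties}, J. Amer. Math. Soc. 8 (1995), 917--942.

\bibitem{SS} M. Schacht and F. Schulenburg, \emph{Sharp thresholds for Ramsey properties of strictly balanced nearly bipartite graphs}, Random Structures Algorithms 52 (2018), 3--40.

\bibitem{Sid} A. Sidorenko, \emph{A correlation inequality for bipartite graphs}, Graphs Combin. 9 (1993), 201--204.

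\bibitem{Zak} P. Zakharov, \emph{Threshold existence for random NAE-$k$-SAT and random hypergraph $2$-colourability}, arXiv:2611.01338.

\end{thebibliography}

\end{document}
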